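\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\ct}{ct}
\newcommand{\om}{\omega}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\bU}{\mathbb U}
\newcommand{\bV}{\mathbb V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\sN}{\mathsf N}
\newcommand{\sP}{\mathsf P}
\newcommand{\sX}{\mathsf X}
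\newcommand{\sY}{\mathsf Y}

\title[Covers with arbitrary ramification profiles]{Loop equations for branched covers of the sphere with arbitrary ramification profiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a residue recursion, in all genera, for the enumeration of branched covers of the sphere with arbitrary ramification profiles over any number of points. For three points this is the enumeration of hypermaps by the degrees of their black faces, white faces and vertices. The spectral curve is a fibre product of rational curves, and the kernel has poles away from the diagonal. We also show that the original Chekhov--Eynard--Orantin recursion, which governs the case of two profiles, cannot govern three or more, with one trivial exception.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{hypermap} is a cover of the sphere branched over three points, or equivalently a bi-colored map. Its three ramification profiles list the degrees of its black faces, white faces and vertices. Dunin-Barkowski, Orantin, Popolitov and Shadrin \cite{DOPS} gave a combinatorial proof that hypermaps are counted by the Chekhov--Eynard--Orantin (CEO) topological recursion \cite{CEO,EO}, provided that two profiles are controlled and the third is summed over.

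This theorem was extended to weighted double Hurwitz numbers in \cite{ACEH,BDKS2}. The most general versions, which also allow unmarked \emph{internal faces} in the fibre of the marked ones, are due to Bonzom, Chapuy, Charbonnier and Garcia-Failde \cite{BCCG} and to Bychkov, Dunin-Barkowski, Kazarian and Shadrin \cite{BDKS3}. All these results control two profiles. At any other branch point they record only the number of preimages, which is what makes the partition function a hypergeometric tau function.

Much less is known once a third profile is controlled. Planar covers with one face were counted by Goulden and Jackson \cite{GJ}, and their generating function is given by the $S$-transform of free probability \cite{NS}. Some planar models with both vertex and face weights were solved by Kazakov, Staudacher and Wynter \cite{KSW}. We do not know of an earlier recursion of topological type for this problem.

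In this paper we control the profiles over any number $k+1$ of points. The weights over the $j$-th point, $1\le j\le k$, form a polynomial $Q_j$, and the spectral curve is
\[
Q_1(u_1)=\dots=Q_k(u_k).
\]
Theorem~\ref{thm:main} computes all the generating functions by a recursion on $2g-2+n$ on this curve. It allows internal faces and an additional content weight. For $k=1$ we recover the recursion of \cite{DOPS}. One would like to have the CEO recursion itself for every $k$, but this is false: by Theorem~\ref{thm:nogo}, apart from one trivial case, no spectral curve with finitely many ramification points produces even the planar three-point function. As in the earlier works, the polynomials $Q_j$ are taken in general position. The weights of internal faces are formal parameters, and we determine the dependence of the initial data on them by fixed point equations, not in closed form.

The proof attaches to a partition function a system of dual differentials which is \emph{additive} in the branch points. This is an all-genus form of the $S$-transform, close in spirit to the approximate factorization of characters \cite{Sn}. The passage to the dual system is the $x$--$y$ duality formula of \cite{BCGLS,Hock,ABDKS1}, which we derive in our setting from the combinatorics of rim hooks. The integrand of our recursion is that of the generalized topological recursion of Alexandrov, Bychkov, Dunin-Barkowski, Kazarian and Shadrin \cite{ABDKS2}. What is new is that it solves the present problem, with a different kernel and a different set of residues. The idea of adding internal faces by deformation comes from \cite{EO,BCCG}. Kernels shaped like ours occur for sums of random matrices \cite{PV} and in Chern--Simons matrix models \cite{BEW}. Recursions with moving poles were recently obtained for spin hypermaps \cite{ABDKS3} and in work on the quartic Kontsevich model \cite{HLW}, where the poles come from a group acting on the curve.

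\subsection{Organization of the paper}
Section~\ref{sec:covers} defines the generating functions. Section~\ref{sec:curve} introduces the spectral curve and states the results. In Section~\ref{sec:loop} we derive the loop equations, and in Section~\ref{sec:solve} we solve them. Section~\ref{sec:CEO} compares the answer with the CEO recursion.

\section{Branched covers of $\PP$}\label{sec:covers}

\subsection{Definitions}
Fix $k\ge1$, distinct points $P_0,\dots,P_k\in\PP$, and polynomials
\[
Q_j(u)=\sum_{i=1}^{a_j}t_{j,i}u^i,\qquad \deg Q_j=a_j,\qquad t_{j,1}=1,\qquad j=1,\dots,k.
\]

\begin{definition}
Consider connected genus $g$ covers of $\PP$, unramified outside $P_0,\dots,P_k$, in which $P_0$ has $n$ labelled preimages, of multiplicities $b_1,\dots,b_n$. Give the weight $t_{j,i}$ to every preimage of $P_j$, $j\geq 1$, of multiplicity $i$. We denote by $h_{g;b_1,\dots,b_n}$ the sum, over isomorphism classes, of the product of these weights divided by the order of the automorphism group.
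\end{definition}

The condition $t_{j,1}=1$ loses nothing, since the degree determines the number of simple preimages from the other multiplicities. Put
\begin{equation}\label{eq:genus}
Z=\exp\sum_{g\ge0,\,n\ge1}\frac{\hbar^{2g-2+n}}{n!}\sum_{b_1,\dots,b_n\ge1}h_{g;b_1,\dots,b_n}\,p_{b_1}\cdots p_{b_n}.
\end{equation}
Let $s_\lambda(p)$ be the Schur functions written in power sums, and let $e_\lambda=\hbar^{-|\lambda|}\dim\lambda/|\lambda|!$. By the Frobenius and Riemann--Hurwitz formulas, $Z$ is the case $G=1$ of
\begin{equation}\label{eq:Z}
Z=\sum_\lambda s_\lambda(p)\,e_\lambda\prod_{j=1}^k\frac{s_\lambda(t_j/\hbar)}{e_\lambda}\prod_{\square\in\lambda}G(\hbar\ct\square).
\end{equation}
Here $\ct\square$ is the content of a box. We allow any $G=e^{\psi(y)}$ with $\psi(0)=0$ and $\psi'$ rational, and then define the numbers $h$ by \eqref{eq:genus} and \eqref{eq:Z}. (The existence of the expansion \eqref{eq:genus} is reproved in Section~\ref{sec:loop}.) As usual \cite{ACEH}, a factor $1+y$ in $G$ adds a branch point whose profile is summed over, and a factor $e^y$ adds simple branch points. Thus \cite{DOPS} is the case $k=1$, $G=1+y$, and hypermaps with three controlled profiles are the case $k=2$, $G=1$.

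\subsection{Generating functions}
We write $x=\log X$ and define
\[
\om_{g,n}=\sum_{b_1,\dots,b_n\ge1}h_{g;b_1,\dots,b_n}\prod_{i=1}^n b_iX_i^{b_i}dx_i+\delta_{g,0}\delta_{n,2}\frac{dX_1dX_2}{(X_1-X_2)^2}.
\]
The pair $(g,n)$ is \emph{stable} if $2g-2+n>0$.

To allow internal faces, that is, unlabelled preimages of $P_0$, take formal parameters $q=(q_1,\dots,q_{a_0})$. Define $\hat\om_{g,n}$ by the same formula with $h_{g;b_1,\dots,b_n}$ replaced by
\[
\sum_{m\ge0}\frac1{m!}\sum_{i_1,\dots,i_m}h_{g;b_1,\dots,b_n,i_1,\dots,i_m}\,q_{i_1}\cdots q_{i_m},
\]
and add $\sum_iq_iX^{-i}dx$ when $(g,n)=(0,1)$. Equivalently,
\begin{equation}\label{eq:insert}
\hat\om_{g,n}=\sum_{m\ge0}\frac1{m!}\sN^m\om_{g,n+m},\qquad \sN\alpha=\Res_{X=0}\sum_i\frac{q_i}{i}X^{-i}\alpha,
\end{equation}
where $\sN$ acts on the last argument.

\section{Spectral curve and topological recursion}\label{sec:curve}

\subsection{The spectral curve}
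We assume \emph{general position}: the values $Q_j(c)$, over all pairs $(j,c)$ with $Q_j'(c)=0$, are pairwise distinct, nonzero, and not poles of $\psi'$. Each $h_{g;b}$ is a polynomial in the $t_{j,i}$, so this case determines all the numbers.

Let $\Sigma$ be the compact Riemann surface of the smooth affine curve
\[
Q_1(u_1)=\dots=Q_k(u_k)=y.
\]
It is connected, because loops around the critical values of $Q_j$ act transitively on the values of $u_j$ and fix the other coordinates. Let $o\in\Sigma$ be the origin. Put
\begin{equation}\label{eq:curve}
X=\frac{u_1\cdots u_k}{y^{k-1}G(y)},\qquad B=B_1+\dots+B_k-(k-1)B_0,
\end{equation}
where
\[
B_j=\frac{du_j\,du_j'}{(u_j-u_j')^2},\qquad B_0=\frac{dy\,dy'}{(y-y')^2}.
\]
Then $X$ is a local coordinate at $o$, and $dx$ is meromorphic on $\Sigma$.

For two points $z,z'$ in a generic fibre of $y$, let $\nu(z,z')$ be the number of coordinates $u_j$ in which they differ. Near such a pair,
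\begin{equation}\label{eq:nu}
B=(1-\nu(z,z'))\,B_0+\text{holomorphic}.
\end{equation}
So $B$ has poles on the diagonal and on the closure $D\subset\Sigma^2$ of the set where $\nu\ge2$.

For each pair $(j,c)$ with $Q_j'(c)=0$, choose \emph{one} point of $\Sigma$ with $u_j=c$. At such a point $u_j$ and $x$ are local coordinates, and the other $u_l$ are holomorphic functions of $y$. Let $\cC$ consist of the chosen points and $o$. Given generic points $z_1,\dots,z_n$, we set $\cC_n=\cC\cup\{z_1,\dots,z_n\}$ and
\begin{equation}\label{eq:P}
(\sP\alpha)(z_0)=\sum_{\xi\in\cC_n}\Res_{z=\xi}\alpha(z)\int_\xi^zB(z_0,\cdot).
\end{equation}

\subsection{The recursion}
Let $\cS(a)=(e^{a/2}-e^{-a/2})/a$ and $1/\cS(a)=\sum_g\beta_ga^{2g}$. We write $d\frac1{dy}$ for the operator $\alpha\mapsto d(\alpha/dy)$, and
\[
\cJ\alpha=\int_{x-\hbar w/2}^{x+\hbar w/2}\alpha=\hbar w\,\cS(\hbar w\partial_x)\frac{\alpha}{dx}.
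\]
Apart from the term with $\psi$, the following definition is taken from \cite{ABDKS2}.

\begin{definition}\label{def:R}
For $A\subset I=\{1,\dots,n\}$ put
\[
T_A=\sum_{g\ge0,\,m\ge1}\frac{\hbar^{2g-2+m+|A|}}{m!}\,\cJ^{\otimes m}\om_{g,m+|A|}(\cdot,\dots,\cdot,z_A).
\]
All $m$ integrals are centred at the same point $z_0$, and in $T_\emptyset$ we subtract $dx\,dx'/(x-x')^2$ from $\om_{0,2}$. With $\pi$ running over the set partitions of $I$, let
\begin{align*}
\cW_{g,n}(z_0,w;z_I)&=[\hbar^{2g-1+n}]\ \frac{dx}{\hbar w}\,e^{T_\emptyset-wy}\sum_\pi\prod_{A\in\pi}T_A,\\
R_{g,n+1}(z_0,z_I)&=-\sum_{r\ge1}\Bigl(-d\frac1{dy}\Bigr)^r[w^r]\cW_{g,n}+\delta_{n,0}\,\beta_g\psi^{(2g)}(y)\,dy.
\end{align*}
\end{definition}

For $(g,n)\ne(0,0)$, the form $\cW_{g,n}$ is a polynomial in $w$ with constant term $\om_{g,n+1}$. The form $R_{g,n+1}$ is exact in $z_0$ and involves only the $\om_{g',n'}$ with $2g'-2+n'<2g-1+n$. For example, $R_{0,3}=d\bigl(B(z_0,z_1)B(z_0,z_2)/(dx\,dy)\bigr)$.

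\begin{theorem}\label{thm:main}
Let $k\ge1$ and let $Q_1,\dots,Q_k$ be in general position.

\textup{(a)} The series $\om_{g,n}$, and the coefficients of $\hat\om_{g,n}$ in $q$, are the expansions at $(o,\dots,o)$ of meromorphic differentials on $\Sigma^n$. We have $\om_{0,1}=y\,dx$ and $\om_{0,2}=B$.

\textup{(b)} For $n\geq0$ and $2g-1+n>0$,
\begin{equation}\label{eq:rec}
\om_{g,n+1}(z_0,z_I)=R_{g,n+1}(z_0,z_I)-\sum_{\xi\in\cC_n}\Res_{z=\xi}R_{g,n+1}(z,z_I)\int_\xi^zB(z_0,\cdot).
\end{equation}

\textup{(c)} The $\hat\om_{g,n}$ satisfy the same recursion, coefficientwise in $q$, with $y$ and $B$ replaced in Definition~\ref{def:R} and in \eqref{eq:rec} by $\hat y=\hat\om_{0,1}/dx$ and $\hat B=\hat\om_{0,2}$. The series $\epsilon=\hat y-y=O(q)$ and $\hat B$ are determined, order by order, by
\begin{align}
\epsilon\,dx&=\sN B-(1-\sP)\sum_{l\ge2}\frac1{l!}\Bigl(-d\frac1{dy}\Bigr)^{l-1}(\epsilon^l dx),\label{eq:disc}\\
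\hat B&=B-(1-\sP)\sum_{l\ge1}\frac1{l!}\Bigl(-d\frac1{dy}\Bigr)^{l}(\epsilon^l\hat B).\label{eq:cyl}
\end{align}
Here $\sP$ is taken with $n=0$ and $n=1$ respectively, and in \eqref{eq:cyl} all operations concern the first argument.
\end{theorem}

\subsection{Relation to the CEO recursion}
The next statement says that the usual local structure is present for every $k$, as in blobbed topological recursion \cite{BS}.

\begin{proposition}\label{prop:local}
\textup{(a)} At every simple zero of $dx$ where $y$ is finite, the $\om_{g,n}$ satisfy the linear and quadratic loop equations of \cite{BEO}.

\textup{(b)} Let $G$ be rational and $(g,n)$ stable. The poles of $\om_{g,n}$ in $z_1$ can lie only at zeros of $dx$, at multiple zeros and poles of $X$ where $y$ is finite, and at points with $(z_1,z_i)\in D$.
\end{proposition}

Let $k=1$, let $G$ be rational with simple zeros and poles, and let the zeros of $dx$ be simple and finite. Then $\Sigma=\PP$, $D$ is empty, and the only poles are at the zeros of $dx$. In this situation the two loop equations are equivalent to the CEO recursion \cite{BEO}. For $G=1+y$ we get $1/X=1/u_1+\sum_it_{1,i}u_1^{i-1}$, which is the curve of \cite{DOPS}.

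A polynomial $Q_j=u$ can be dropped from the list, so the following theorem covers all the cases with more than two controlled profiles.

\begin{theorem}\label{thm:nogo}
Let $k\ge2$ and $a_1,\dots,a_k\ge2$, in general position. Exclude the case $k=2$, $a_1=a_2=2$, $G=1$. Then the series $\om_{0,3}$ is not a finite sum of products $\alpha(X_1)\alpha'(X_2,X_3)$. Consequently it is not produced by the CEO recursion on any spectral curve with finitely many ramification points. In the excluded case all stable $\om_{g,n}$ vanish.
\end{theorem}

\section{Loop equations and combinatorics}\label{sec:loop}

\subsection{Adding rim hooks}
In this subsection and the next, $y$ is a formal variable and the partition function is more general than \eqref{eq:Z}. Let $\varphi_{g,n}$ be symmetric $n$-differentials with coefficients in $\C[[y_1,\dots,y_n]]$, with $\varphi_{0,1}=O(y)\,dy$. A partition defines a functional on $1$-forms,
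\[
L_\lambda=\sum_{\square\in\lambda}\int_{\hbar(\ct\square-1/2)}^{\hbar(\ct\square+1/2)}=\sum_{i}\int_{\hbar(1/2-i)}^{\hbar(\lambda_i+1/2-i)}.
\]
We set
\[
F(L)=\exp\sum_{g\ge0,\,n\ge1}\frac{\hbar^{2g-2+n}}{n!}L^{\otimes n}\varphi_{g,n},\qquad Z_\varphi=\sum_\lambda s_\lambda(p)\,e_\lambda F(L_\lambda).
\]
The \emph{dual differentials} are
\begin{equation}\label{eq:theta}
\theta_{g,n}=\varphi_{g,n}-\delta_{n,1}\beta_g(\log y)^{(2g)}dy+\delta_{g,0}\delta_{n,2}B_0 .
\end{equation}
Define $x$ by $\theta_{0,1}=-x\,dy$, so that $X=e^x=y+O(y^2)$. With $\cI_i=\int_{y_i-\hbar v_i/2}^{y_i+\hbar v_i/2}$, let
\begin{equation}\label{eq:U}
U=\exp\Bigl(\sum_{i=1}^nv_ix_i+\sum_{g,m}\frac{\hbar^{2g-2+m}}{m!}(\cI_1+\dots+\cI_n)^{\otimes m}\theta_{g,m}\Bigr),
\end{equation}
where $B_0$ is omitted from the terms $(\cI_i\otimes\cI_i)\theta_{0,2}$. This is a series in $\hbar^2$ with coefficients in $K[v]$, where $K$ is the field of iterated Laurent series in the sector $|y_1|\ll\dots\ll|y_n|$. We write $\Res$ for the iterated residue at the origin.

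Define operators $\cE_b(w)$ by
\begin{equation}\label{eq:E}
\sum_{b\in\mathbb Z}X^b\cE_b(w)=\frac{1}{\hbar w\cS(\hbar w)}\,e^{\hbar w\sum_{i\ge1}\cS(i\hbar w)X^{-i}p_i}\;e^{\hbar w\sum_{i\ge1}\cS(i\hbar w)X^{i}\,i\partial_{p_i}}.
\end{equation}
We use the following standard consequence of the boson--fermion correspondence, see \cite[Section 2]{OP} and \cite[Section 2]{BDKS1}. For $b\ne0$,
\[
\cE_b(w)s_\mu=\sum_\lambda\pm e^{\hbar w\bar c}s_\lambda .
\]
Here $\lambda$ is obtained from $\mu$ by removing a rim hook of length $b$ (adding one of length $-b$ if $b<0$), $\bar c$ is the mean content of the hook, and the sign is that of the Murnaghan--Nakayama rule.

\begin{lemma}\label{lem:hook}
For all $b\in\mathbb Z^n$,
\begin{equation}\label{eq:hook}
b_1\cE_{b_1}(w_1)\cdots b_n\cE_{b_n}(w_n)Z_\varphi\Big|_{p=0}=\Res\,U\big|_{v=b}\prod_{i=1}^ne^{w_iy_i}X_i^{-b_i}\frac{dy_i}\hbar .
\end{equation}
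\end{lemma}

\begin{proof}
We follow Frobenius's computation of the character of a cycle. Fix $\lambda$ and $b\ne0$, take $N$ large, and put $l_i=\lambda_i-i+N$. Then $e_\lambda=\hbar^{-|\lambda|}\prod_{i<j}(l_i-l_j)/\prod_il_i!$. The rational function
\[
f(l)=\hbar^{-b}\frac{l!}{(l+b)!}\prod_{j=1}^N\frac{l+b-l_j}{l-l_j}
\]
has at most simple poles at the $l_i$. It has no others, since $0,\dots,|b|-1$ are among the $l_j$. Its residue at $l_i$ is $\pm b\,e_\mu/e_\lambda$, where $\mu$ is obtained by replacing $l_i$ with $l_i+b$ and reordering, and the sign is the one above. The residue is zero if there is no such $\mu$.

Put $y=\hbar(l-N+\frac{b+1}2)$ and $\cI=\int_{y-\hbar b/2}^{y+\hbar b/2}$. At $l=l_i$ we have $y=\hbar\bar c$ and $L_\mu=L_\lambda+\cI$. For the empty partition, $f$ equals
\[
\gamma_b(y)=\hbar^{-b}\frac{(l-N)!}{(l-N+b)!}=\exp\Bigl(-b\frac{\cS(\hbar b\partial_y)}{\cS(\hbar\partial_y)}\log y\Bigr).
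\]
A double integral of $B_0$ is the logarithm of a cross-ratio, so in general $f=\gamma_b\,e^{(\cI\otimes L_\lambda)B_0}$. Since $F(L_\lambda+\cI)$ is a power series in $y$ and $\hbar$, the sum of the residues at the points $\hbar\bar c$ is the residue at $y=0$ of the expansion in $\hbar$. Thus
\[
b\,\cE_b(w)\sum_\lambda s_\lambda e_\lambda F(L_\lambda)=\sum_\lambda s_\lambda e_\lambda\Res_{y=0}\frac{dy}\hbar\,e^{wy}\gamma_b(y)\,e^{(\cI\otimes L_\lambda)B_0}F(L_\lambda+\cI).
\]
For $b=0$ both sides vanish. The same argument applies with $e^{(\cI\otimes L)B_0}F(L+\cI)$ in place of $F(L)$, so we may iterate. After $n$ steps we take $\lambda=\emptyset$. By \eqref{eq:theta}, the resulting product
\[
\prod_i\gamma_{b_i}(y_i)\prod_{i<j}e^{(\cI_i\otimes\cI_j)B_0}\,F(\cI_1+\dots+\cI_n)
\]
equals $U|_{v=b}\prod_iX_i^{-b_i}$.
\end{proof}

Define $U_A$ by \eqref{eq:U} for every subset $A$ of the indices, and define connected parts by $U_A=\sum_\pi\prod_{A'\in\pi}U^\circ_{A'}$, with $\pi$ a set partition of $A$. On expanding the exponential, $U^\circ$ collects the products of factors $(\cI_{i_1}\otimes\dots\otimes\cI_{i_m})\theta_{g,m}$ that connect all the indices. With its prefactor, such a factor is divisible by $\hbar^{2g-2+2m}v_{i_1}\cdots v_{i_m}$. The factor of type $(0,1)$, combined with $v_ix_i$, is divisible by $\hbar^2v_i^3$. Connectedness forces $\sum(m-1)\ge n-1$. Hence
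\[
U^\circ\prod_{i=1}^n\frac{dy_i}{\hbar v_i}=\sum_{g\ge0}\hbar^{2g-2+n}\,\bU_{g,n},\qquad \bU_{0,1}=\frac{dy}{v}.
\]
For $(g,n)\ne(0,1)$ the same count shows that $\bU_{g,n}$ is a polynomial in $v$ with constant term $\theta_{g,n}$, and that its other terms involve only the $\theta_{g',n'}$ with $2g'+n'<2g+n$.

\begin{lemma}\label{lem:onto}
The series $Z_\varphi$ has the form \eqref{eq:genus}, with $\om_{0,1}=y\,dx$. Conversely, every series of the form \eqref{eq:genus} with $h_{0;1}=1$ equals $Z_\varphi$ for some $\varphi$.
\end{lemma}

\begin{proof}
For $b>0$ we have $\cE_b(0)=b\,\partial_{p_b}$. So the connected part of \eqref{eq:hook} at $w=0$ gives the expansion \eqref{eq:genus}, with
\[
b_1\cdots b_n\,h_{g;b_1,\dots,b_n}=\Res\,\bU_{g,n}\big|_{v=b}\prod_iX_i^{-b_i}.
\]
For $(g,n)=(0,1)$ the right-hand side is $\Res X^{-b}y\,dx$, and $y=X+O(X^2)$ can be prescribed by the choice of $\varphi_{0,1}$. Otherwise it is $\Res\varphi_{g,n}\prod_iX_i^{-b_i}$ plus terms determined by the earlier $\varphi_{g',n'}$. We can therefore solve for the $\varphi_{g,n}$ inductively.
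\end{proof}

\subsection{Duality}
Let $\om_{g,n}$ be the differentials of $Z_\varphi$, and let $\cJ_i$ be $\cJ$ taken at $(x_i,w_i)$. Put
\[
V=\exp\Bigl(-\sum_{i=1}^nw_iy_i+\sum_{g,m}\frac{\hbar^{2g-2+m}}{m!}(\cJ_1+\dots+\cJ_n)^{\otimes m}\om_{g,m}\Bigr),
\]
where $dx\,dx'/(x-x')^2$ is subtracted in the terms $(\cJ_i\otimes\cJ_i)\om_{0,2}$. Define $\bV_{g,n}$ by
\[
V^\circ\prod_{i=1}^n\frac{dx_i}{\hbar w_i}=\sum_{g\geq0}\hbar^{2g-2+n}\,\bV_{g,n}.
\]
As above, $\bV_{g,n}|_{w=0}=\om_{g,n}$ for $(g,n)\neq(0,1)$. If the arguments are numbered from $0$, then $\bV_{g,n+1}|_{w_1=\dots=w_n=0}=\cW_{g,n}$.

Consider $n$-differentials with coefficients in $K[v,w]$. Write $\sim$ for equality modulo the images of the operators $\nabla_i=d_i+w_i\,dy_i-v_i\,dx_i$. This relation can be written in either of the forms
\begin{equation}\label{eq:rules}
v_i\alpha\sim\Bigl(d_i\frac1{dx_i}+w_i\frac{dy_i}{dx_i}\Bigr)\alpha,\qquad w_i\alpha\sim\Bigl(-d_i\frac1{dy_i}+v_i\frac{dx_i}{dy_i}\Bigr)\alpha .
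\end{equation}
The operators for different $i$ commute. By division with remainder, each class has exactly one representative free of $v$, and exactly one free of $w$. In particular, multiplication by $v_i$ or by $w_i$ is injective on classes.

\begin{lemma}\label{lem:dual}
For $(g,n)\ne(0,1)$ we have $\bU_{g,n}\sim\bV_{g,n}$.
\end{lemma}

\begin{proof}
Apply a product of $n$ operators \eqref{eq:E} to $Z_\varphi$ and set $p=0$. The result is $V\prod_ie^{w_iy_i}/(\hbar w_i)$. Indeed, the right-hand exponentials shift $p$ and produce the power series parts of the $\om_{g,m}$. The commutators produce the singular part of $(\cJ_i\otimes\cJ_j)\om_{0,2}$ for $i<j$. Finally,
\[
\frac12(\cJ\otimes\cJ)\Bigl(\frac{dX\,dX'}{(X-X')^2}-\frac{dx\,dx'}{(x-x')^2}\Bigr)=-\log\cS(\hbar w).
\]

The residues $\Res\,\alpha|_{v=b}\prod_ie^{w_iy_i}X_i^{-b_i}$, for $b\in\mathbb Z^n$, depend only on the class of $\alpha$, and they determine its representative free of $v$. Hence Lemma~\ref{lem:hook} says that
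\[
V\prod_iv_i\,dx_i\sim U\prod_iw_i\,dy_i .
\]
The relation $\sim$ respects products in disjoint sets of variables, so the same holds for connected parts. It remains to cancel $\prod_iv_iw_i$.
\end{proof}

Both of the operators
\[
\sX_i=\sum_{r\ge0}\Bigl(d_i\frac1{dx_i}\Bigr)^r[v_i^rw_i^0],\qquad \sY_i=\sum_{r\ge0}\Bigl(-d_i\frac1{dy_i}\Bigr)^r[v_i^0w_i^r]
\]
annihilate the image of $\nabla_i$. Lemma~\ref{lem:dual} therefore gives
\begin{gather}
\om_{g,n}=\sX_1\cdots\sX_n\bU_{g,n},\qquad \theta_{g,n}=\sY_1\cdots\sY_n\bV_{g,n},\label{eq:closed}\\
\sY_0\cW_{g,n}=\sX_1\cdots\sX_n\bU_{g,n+1}\big|_{v_0=0}.\label{eq:mixed}
\end{gather}
In particular, $\om_{0,2}=\theta_{0,2}$.

\subsection{Additivity}
Take one polynomial $Q(u)=\sum t_iu^i$ with $t_1=1$. Lemma~\ref{lem:onto} applies to
\[
\sum_\lambda s_\lambda(p)s_\lambda(t/\hbar)=\exp\sum_i\frac{t_ip_i}{i\hbar}
\]
and shows that $s_\lambda(t/\hbar)/e_\lambda$ has the form $F(L_\lambda)$. We mark the corresponding objects with a superscript $Q$. In the coordinate $z=X$ we have $y=Q(z)$ and $\om^Q_{0,2}=dz_1dz_2/(z_1-z_2)^2$, and the stable $\om^Q_{g,n}$ vanish.

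\begin{lemma}\label{lem:one}
For stable $(g,n)$, the differential $\theta^Q_{g,n}$ is rational. In each variable $z_i\in\PP$ it has poles only at the zeros of $Q'$ and, if $n=1$, at $0$. Moreover, let $Q'(c)=0$ and let $f$ be holomorphic at $Q(c)$. Then, for all $(g,n)\neq(0,1)$ and $v_1\in\C$,
\begin{equation}\label{eq:good}
\Res_{z_1=c}f(y_1)\,z_1^{-v_1}\,\bU^Q_{g,n}=0 .
\end{equation}
\end{lemma}

\begin{proof}
The form $\bV^Q_{g,n}$ is rational, with poles only at $z_i=0$, $z_i=\infty$ and $z_i=z_j$. By \eqref{eq:closed}, $\theta^Q_{g,n}$ has at most these poles and the zeros of $Q'$. For stable $(g,n)$ with $n\ge2$ it is a power series at the origin, which excludes $z_i=0$ and $z_i=z_j$.

Let $a=\deg Q$ and let $z_1\to\infty$. The part of $\log V^Q$ involving $(z_1,w_1)$ is
\[
w_1\bigl(\cS(\hbar w_1\partial_{x_1})-1\bigr)Q(z_1)-\log\cS(\hbar w_1)+\sum_{j>1}(\cJ_1\otimes\cJ_j)\om^Q_{0,2}.
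\]
Its coefficient of $w_1^{r+1}$ is $O(z_1^{ra-1})$ for every $r\geq0$, and this bound is preserved by products. Thus $[w_1^r]\bV^Q_{g,n}=O(z_1^{ra-2})\,dz_1$. Each application of $d\frac1{dy}$ lowers the exponent by $a$, so $\theta^Q_{g,n}$ is holomorphic at infinity.

Finally, $\bU^Q_{g,n}$ is obtained from $\bV^Q_{g,n}$ by the second rule in \eqref{eq:rules}. So $z_1^{-v_1}\bU^Q_{g,n}$ is a sum of terms $(-d\frac1{dy_1})^r\alpha_r$ with $\alpha_r$ holomorphic at $c$. Integration by parts gives \eqref{eq:good}.
\end{proof}

We return to \eqref{eq:Z}. The content product is $F(L_\lambda)$ for $\varphi_{g,n}=\delta_{n,1}\beta_g\psi^{(2g)}dy$. Multiplying the functions $F$ adds the systems $\varphi$, so $Z=Z_\varphi$ with $\varphi$ a sum of $k+1$ systems. By \eqref{eq:theta}, the series $X$ and $\theta_{0,2}$ are exactly the $X$ and $B$ of \eqref{eq:curve}. For stable $(g,n)$,
\begin{equation}\label{eq:add}
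\theta_{g,n}=\sum_{j=1}^k\theta^{Q_j}_{g,n}+\delta_{n,1}\beta_g\bigl((k-1)\log y+\psi\bigr)^{(2g)}dy,
\end{equation}
where $\theta^{Q_j}_{g,n}$ is pulled back to $\Sigma^n$ by $u_j$. Hence the coefficients of $U$ are meromorphic on $\Sigma^n$. Together with \eqref{eq:closed} and \eqref{eq:insert}, this proves Theorem~\ref{thm:main}(a).

\begin{remark}
Equations \eqref{eq:closed} and \eqref{eq:add} give a closed formula for $\om_{g,n}$, and they do not use general position. So for rational $G$ the series $\om_{g,n}/\prod_idX_i$ are algebraic for all $Q_1,\dots,Q_k$.
\end{remark}

\begin{example}
Let $G=1$, $Q_1=u+su^3$ and $Q_2=u+tu^3$. The closed formula gives $\om_{1,1}=(st\,X^2+\cdots)\,dX$ and $\om_{0,3}=(2st+\cdots)\,dX_1dX_2dX_3$. These terms count the covers of degree $3$ whose monodromies at $P_1$ and $P_2$ are equal $3$-cycles and inverse $3$-cycles, respectively.
\end{example}

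\subsection{Loop equations}
Let $\cA_n$ be the space of forms in $z_0$ spanned by the Taylor coefficients of $B(z_0,z)$ at the points $z=\xi\in\cC_n$. The coefficients of a linear combination may depend meromorphically on $z_1,\dots,z_n$.

\begin{lemma}\label{lem:A}
\textup{(i)} If $\alpha$ has no residues on $\cC_n$, then $\sP\alpha\in\cA_n$ and $\alpha-\sP\alpha$ is holomorphic on $\cC_n$.

\textup{(ii)} An element of $\cA_n$ that is holomorphic on $\cC_n$ is zero. In particular, $\sP=1$ on $\cA_n$.

\textup{(iii)} The Laurent coefficients of an element of $\cA_n$ at $z_n=\xi\in\cC_{n-1}$ lie in $\cA_{n-1}$.
\end{lemma}

\begin{proof}
The points of $\cC_n$ have distinct values of $y$, so $B$ is holomorphic at $(\xi,\xi')$ for $\xi\neq\xi'$. Near $(\xi,\xi)$ write $B=B_j+\sum_{l\ne j}(B_l-B_0)$, choosing $j$ so that $u_j$ is a local coordinate. The sum over $l$ is holomorphic. Hence the Taylor coefficients at $\xi$ have principal parts $r(u_j-u_j(\xi))^{-r-1}du_j$, $r\ge1$, at $\xi$, and no other poles on $\cC_n$. This gives (i) and (ii). For (iii), expand the generators and their coefficients in $z_n$.
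\end{proof}

\begin{proposition}[Loop equations]\label{prop:loop}
For $(g,n)\ne(0,0)$,
\begin{equation}\label{eq:loop}
\sY_0\cW_{g,n}-\delta_{n,0}\,\beta_g\psi^{(2g)}(y)\,dy\in\cA_n .
\end{equation}
\end{proposition}

\begin{proof}
Expand a stable $\theta^{Q_j}_{g',m}$ in partial fractions in its first variable. Let $c$ be a zero of $Q_j'$ and let $\xi\in\cC$ be the point chosen over it. By \eqref{eq:good} at $v=0$ there is no residue at $c$, so the part belonging to $c$ is $\Res_\xi\theta^{Q_j}_{g',m}\int_\xi B_j(z_0,\cdot)$. Near $\xi$, the function $\int_\xi(B-B_j)(z_0,\cdot)$ is holomorphic in $y$. By \eqref{eq:good} again, we may replace $B_j$ with $B$. So this part is a combination of Taylor coefficients of $B$ at $\xi$.

Let $n\ge1$. Every term of $\bU_{g,n+1}|_{v_0=0}$ depends on $z_0$ through one undifferentiated argument of one factor $\theta_{g',m}$, with $m\ge2$. The other arguments of that factor are differentiated and evaluated among $z_1,\dots,z_n$. Such a term lies in $\cA_n$: by definition if the factor is $B$, and by the previous paragraph and Lemma~\ref{lem:one} otherwise. The operators $\sX_1,\dots,\sX_n$ preserve $\cA_n$, and \eqref{eq:mixed} gives the claim.

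Let $n=0$. Then $\sY_0\cW_{g,0}=\theta_{g,1}$ is given by \eqref{eq:add}, and the parts at the zeros of $Q_j'$ have been treated. Put $\rho=-\beta_g(\log y)^{(2g)}dy$, a multiple of $y^{-2g}dy$. By \eqref{eq:theta}, $\theta^{Q_j}_{g,1}-\rho$ is holomorphic at $o$. The remaining terms of \eqref{eq:loop} are therefore
\[
\sum_{j=1}^k\Res_o\rho\int_oB_j(z_0,\cdot)-(k-1)\rho(z_0)=\Res_o\rho\int_oB(z_0,\cdot)\in\cA_0.\qedhere
\]
\end{proof}

\section{Solution of the loop equations}\label{sec:solve}

\subsection{The case without internal faces}
Integration by parts in \eqref{eq:closed} gives
\begin{equation}\label{eq:mellin}
\Res_{z_1=\xi}X_1^{-v_1}\om_{g,n}=\sX_2\cdots\sX_n\Res_{z_1=\xi}X_1^{-v_1}\bU_{g,n}
\end{equation}
for every number $v_1$ such that $X^{-v_1}$ has a branch meromorphic at $\xi$.

\begin{lemma}\label{lem:poles}
For stable $(g,n)$, the polar divisor of $\om_{g,n}$ lies in the union of the sets $\{(z_i,z_l)\in D\}$ and of finitely many sets $\{z_i=\xi\}$. Here $\xi$ is neither $o$ nor a zero of $dy$.
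\end{lemma}

\begin{proof}
By \eqref{eq:closed} and \eqref{eq:add}, the only other candidates are the diagonals and the sets $\{z_i=\xi\}$ with $\xi=o$ or $dy(\xi)=0$. The diagonals and the sets $\{z_i=o\}$ are irreducible and pass through $(o,\dots,o)$, where $\om_{g,n}$ is a power series. So they are not polar.

Let $dy(\xi)=0$, so that $Q_j'(u_j(\xi))=0$ for one $j$. Fix generic $z_2,\dots,z_n$. Call a form $\alpha(z_1,v_1)$ \emph{good} if
\[
\Res_{z_1=\xi}f(y_1)\,u_j(z_1)^{-v_1}\alpha=0
\]
for all $v_1$ and all $f$ holomorphic at $y(\xi)$. Good forms remain good when multiplied by holomorphic functions of $y_1$. Holomorphic forms are good, and so by \eqref{eq:good} the coefficients of $U^{Q_j}dy_1$ are good.

By \eqref{eq:curve}, \eqref{eq:add} and general position, both $x-\log u_j$ and the coefficients of $U/U^{Q_j}$ are holomorphic functions of $y_1$ near $\xi$. Hence $U\,dy_1$ is good. The same holds for every set of indices containing $1$, so $U^\circ dy_1$ and $\bU_{g,n}$ are good. Taking $f=(u_j/X)^{v_1}$, we see that \eqref{eq:mellin} vanishes for all $v_1$. Since $x$ is a local coordinate at $\xi$, the form $\om_{g,n}$ is holomorphic there.
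\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(b)}]
Write $\om=\om_{g,n+1}$ and $R=R_{g,n+1}$. The left-hand side of \eqref{eq:loop} is $\om-R$, so $\om-R=\sP(\om-R)$ by Lemma~\ref{lem:A}. The set $D$ does not meet $\cC_n\times\cC_n$. So $\om$ is holomorphic on $\cC_n$ by Lemma~\ref{lem:poles}, and $\sP\om=0$. Thus $\om=R-\sP R$.
\end{proof}

\subsection{Internal faces}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(c)}]
We work coefficientwise in $q$. By Lemma~\ref{lem:poles}, a stable $\om_{g,m}$ is holomorphic at every point of $(\cC_n)^m$. By \eqref{eq:insert}, the stable $\hat\om_{g,m}$, as well as $\hat B-B$ and $\epsilon\,dx-\sN B$, are then holomorphic when all their arguments lie in $\cC_n$.

Apply $\sN$ to $m$ additional arguments in Definition~\ref{def:R} and sum over $m$. The blocks of $\pi$ that meet $I$ become the $\hat T_A$. The other blocks exponentiate to $e^{\hat T_\emptyset-T_\emptyset}$. Hence
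\begin{equation}\label{eq:resum}
\sum_{m\ge0}\frac1{m!}\sN^m\cW_{g,n+m}=e^{w\epsilon}\,\hat\cW_{g,n}.
\end{equation}
Consider the following operator on forms in $z_0$:
\[
\Phi\alpha=\sum_{l\ge0}\frac1{l!}\Bigl(-d\frac1{dy}\Bigr)^l(\epsilon^l\alpha).
\]
By Lagrange inversion, it is the pull-back under the formal change of variable that turns $\hat y=y+\epsilon$ into $y$. Therefore $\Phi(f(\hat y)d\hat y)=f(y)dy$ and $d\frac1{dy}\circ\Phi=\Phi\circ d\frac1{d\hat y}$. It follows that
\[
\sY_0\bigl(e^{w\epsilon}\hat\cW_{g,n}\bigr)=\Phi\sum_{r\ge0}\Bigl(-d\frac1{d\hat y}\Bigr)^r[w^r]\hat\cW_{g,n},\qquad (g,n)\neq(0,0).
\]
By Lemma~\ref{lem:A}(iii), $\sN^m$ maps $\cA_{n+m}$ to $\cA_n$. So \eqref{eq:loop} and \eqref{eq:resum} give
\begin{equation}\label{eq:hatloop}
\Phi(\hat\om_{g,n+1}-\hat R_{g,n+1})\in\cA_n[[q]],\qquad \Phi\hat B\in\cA_1[[q]].
\end{equation}
For $g=n=0$, the terms of \eqref{eq:resum} with $m\ge1$ add up to $(e^{w\epsilon}-1)\,dx/w$, and we get
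\[
\sum_{l\ge1}\frac1{l!}\Bigl(-d\frac1{dy}\Bigr)^{l-1}(\epsilon^ldx)\in\cA_0[[q]].
\]
Thus $1-\sP$ annihilates this sum and $\Phi\hat B$. The first paragraph shows that $\sP(\epsilon\,dx)=\sN B$ and $\sP\hat B=B$. This proves \eqref{eq:disc} and \eqref{eq:cyl}.

Let $\hat\sP$ be the operator \eqref{eq:P} with kernel $\hat B$, and put
\[
\Delta=\hat\om_{g,n+1}-\hat R_{g,n+1}+\hat\sP\hat R_{g,n+1}.
\]
The form $\hat R_{g,n+1}$ is exact. By Lemma~\ref{lem:A}(i) and the first paragraph, $\Delta$ is holomorphic on $\cC_n$. On the other hand, $\Phi\hat\sP\hat R_{g,n+1}$ is a combination of Taylor coefficients of $\Phi\hat B(z_0,z)$ at points $z\in\cC_n$. So $\Phi\Delta\in\cA_n[[q]]$ by \eqref{eq:hatloop} and Lemma~\ref{lem:A}(iii). Since $\Phi=1+O(q)$, a term of lowest degree in $\Delta$ would lie in $\cA_n$ and be holomorphic on $\cC_n$. By Lemma~\ref{lem:A}(ii), $\Delta=0$.
\end{proof}

\section{Comparison with the CEO recursion}\label{sec:CEO}

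\subsection{Fixed poles}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Let $\xi$ be a point where $y$ is finite and $dy\ne0$. By \eqref{eq:theta}, \eqref{eq:add} and Lemma~\ref{lem:one}, the form $\theta_{g,1}+\beta_g\,\partial_y^{2g}x\,dy$ is holomorphic at $\xi$. So, as a function of $z_1$ near $\xi$,
\begin{equation}\label{eq:near}
X_1^{-v_1}U=\exp\Bigl(-v_1\frac{\cS(\hbar v_1\partial_{y_1})}{\cS(\hbar\partial_{y_1})}x_1\Bigr)\cdot(\text{holomorphic}).
\end{equation}
In particular, if $x$ is holomorphic at $\xi$, then so is $\bU_{g,n}$.

(a) Let $\xi$ be a simple zero of $dx$ with $y(\xi)$ finite, and let $\sigma$ be the local involution. General position gives $dy(\xi)\neq0$. By Lemma~\ref{lem:dual} and the first rule in \eqref{eq:rules}, $e^{wy}\cW_{g,n}$ is a sum of terms $(d\frac1{dx})^r\alpha_r$ with $\alpha_r$ holomorphic at $\xi$. The $\sigma$-invariant part of $\alpha_r$ is $f(x)dx$ with $f$ holomorphic. Hence the invariant part of $e^{wy}\cW_{g,n}$ is holomorphic.

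The coefficient of $w^0$ in $e^{wy}\cW_{g,n}$ is $\om_{g,n+1}$, which gives the linear loop equation. The coefficient of $w^1$ is $H(z,z)/(2dx)$, where
\[
H(z,z')=\om_{g-1,n+2}(z,z',z_I)+\sum_{\substack{g_1+g_2=g\\ I_1\sqcup I_2=I}}\om_{g_1,|I_1|+1}(z,z_{I_1})\,\om_{g_2,|I_2|+1}(z',z_{I_2})
\]
and $\om_{0,2}(z,z)$ is regularized as in Definition~\ref{def:R}. So $(H(z,z)+H(\sigma z,\sigma z))/dx^2$ is holomorphic. By the linear equation it stays holomorphic after adding $2H(z,\sigma z)/dx^2$. Hence $H(z,\sigma z)/dx^2$ is holomorphic, which is the quadratic loop equation.

(b) The zeros of $dy$ are covered by Lemma~\ref{lem:poles}. Let $\xi$ be as in \eqref{eq:near}. If $x$ is a local coordinate there, \eqref{eq:closed} shows that $\om_{g,n}$ is holomorphic. If $X^{\pm1}$ has a simple zero at $\xi$, take $v_1=\mp b$ with $b$ a positive integer. The exponential in \eqref{eq:near} is then a product of $b$ shifts of $X^{\pm1}$, so it is holomorphic. By \eqref{eq:mellin}, $\om_{g,n}$ has at most a simple pole at $\xi$. By \eqref{eq:rec} it has no residue.

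Finally, let $y(\xi)=\infty$. Call $f$ \emph{small} if $f\,dy$ is holomorphic at $\xi$. Small functions are closed under products and under $\partial_y$, and they include the functions that are $O(y^{-2})$. We claim that every term of $\log U$ involving $z_1$ is small. For the stable $\theta$'s and for $B(z_1,z_i)$ this holds because these forms are holomorphic at $\xi$. For $\theta_{0,1}$ it holds because $\partial_y^2x=O(y^{-2})$. The remaining terms come from
\[
\frac{B_j-B_0}{dy\,dy'}=\partial_y\partial_{y'}\log\frac{u_j-u_j'}{y-y'}.
\]
The Taylor coefficients of this function on the diagonal are polynomials of weight at least $2$ in the quantities $\partial_y^{r+1}u_j/\partial_yu_j=O(y^{-r})$ of weight $r$. This proves the claim. So $\bU_{g,n}$ is holomorphic at $\xi$, and unless $dx(\xi)=0$ the operator $\sX_1$ preserves this property.
\end{proof}

\subsection{Moving poles}

\begin{proof}[Proof of Theorem~\ref{thm:nogo}]
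Formula \eqref{eq:closed} reads
\[
\om_{0,3}=\theta_{0,3}+d_1\frac{B(z_1,z_2)B(z_1,z_3)}{dx_1\,dy_1}+\text{two cyclic shifts of the last term}.
\]
Take a generic pair $(\xi_1,\xi_2)$ in a fibre of $y$ that differs exactly in the coordinates $u_1$ and $u_2$. By \eqref{eq:nu}, the coefficient of $dy_1dy_2/(y_1-y_2)^3$ in $\om_{0,3}$ at this pair is
\begin{equation}\label{eq:lead}
2\left(\frac{B(\xi_1,z_3)}{dx(\xi_1)}-\frac{B(\xi_2,z_3)}{dx(\xi_2)}\right).
\end{equation}
We show that this form in $z_3$ is not zero.

If $k\ge3$, or if $a_1\ge3$ or $a_2\ge3$, the fibre contains a point $\xi$ with $\nu(\xi_1,\xi)=1$ and $\nu(\xi_2,\xi)\ge2$. At $z_3=\xi$ only the second term of \eqref{eq:lead} has a pole.

Let $k=a_1=a_2=2$. The poles at $z_3=\xi_1$ cancel only if $\partial_yx(\xi_1)+\partial_yx(\xi_2)=0$. By Vieta's formula, $u_j(\xi_1)u_j(\xi_2)=-y/t_{j,2}$, so $X(\xi_1)X(\xi_2)$ is a constant multiple of $G(y)^{-2}$. Cancellation therefore forces $G=1$.

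Thus, outside the excluded case, $\om_{0,3}$ has a pole in $z_1$ that moves with $z_2$. Suppose that the series $\om_{0,3}$ is a finite sum of products. Its Taylor coefficients in $(z_2,z_3)$ at $(o,o)$ then span a finite-dimensional space of meromorphic forms in $z_1$. By analytic continuation, $\om_{0,3}(\cdot,z_2,z_3)$ lies in this space for all generic $z_2,z_3$. Its poles then lie in a fixed finite set, which is a contradiction.

The CEO recursion expresses $\om_{0,3}(z_1,z_2,z_3)$ as a finite sum of residues in which $z_1$ enters only through the kernel. Only finitely many Taylor coefficients of the kernel contribute, so the result is a finite sum of products. This proves the second assertion.

In the excluded case the monodromies at $P_1$ and $P_2$ square to the identity. The dessin of a connected cover is then a path or a cycle, so $g=0$ and $n\le2$.
\end{proof}

\end{document}
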